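\documentclass[11pt,twoside,reqno]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\diml}{dim_L}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Interior points of self-similar sets]{Interior points of self-similar sets and of their Birkhoff level sets}
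\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a self-similar set on the real line with similarity dimension greater than one contains an interval for almost every choice of translations. Under the usual bound on the contraction ratios, so does every Birkhoff level set of Lyapunov dimension greater than one. The proof also gives a H\"older continuous density for almost every Bernoulli convolution with parameter in $(\frac12,1)$, and it verifies Palis's conjecture on sums of affine Cantor sets for almost every pair.
\end{abstract}

\maketitle

\section{Introduction}

Consider the shift $\sigma$ on $\Sigma=\{1,\ldots,N\}^\N$ and a continuous potential $\Phi\colon\Sigma\to\R^p$. The Birkhoff averages of $\Phi$ define the level sets
$$
E_\Phi(\alpha)=\Bigl\{\iii\in\Sigma:\lim_{n\to\infty}\tfrac1n\sum_{k=0}^{n-1}\Phi(\sigma^k\iii)=\alpha\Bigr\},
$$
and multifractal analysis asks how large their images are under the coding map $\pi$ of an iterated function system. For strongly irreducible, non-compact planar affine systems with the strong open set condition, B\'ar\'any, Jordan, K\"aenm\"aki, and Rams \cite{BJKR} proved that
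\begin{equation}\label{eq:spectrum}
\dimh(\pi E_\Phi(\alpha))=\sup\Bigl\{\diml(\mu):\mu\text{ is invariant and }\int_\Sigma\Phi\dd\mu=\alpha\Bigr\}
\end{equation}
for interior values of $\alpha$, where $\diml$ is the Lyapunov dimension. Their lower bound comes from subsystems to which the theorem of B\'ar\'any, Hochman, and Rapaport \cite{BHR} applies. B\'ar\'any and Mohammadpour \cite{BM} have since computed the Lyapunov spectrum in $\R^3$, and Li, Pan, and Zhang \cite{LPZ} the dimension of separated Zariski dense self-affine sets in every $\R^d$.

When overlaps are allowed, the right-hand side of \eqref{eq:spectrum} can exceed the dimension of the ambient space. Dimension then says little, and one expects the sets to contain open sets for typical translations. To our knowledge, this has been open even on the line and even for $\Phi=0$, when the level set is the whole attractor. Typical attractors in this range have positive Lebesgue measure; see Falconer \cite{Falconer} and Jordan, Pollicott, and Simon \cite{JPS}. That is not enough: answering a question of Peres and Solomyak \cite{PS00}, Cs\"ornyei, Jordan, Pollicott, Preiss, and Solomyak \cite{CJPPS} found planar self-similar sets of positive measure with empty interior. The results of Peres and Schlag \cite{PSch} and of Feng and Feng \cite{FF} give interior points for typical translations on the line when the similarity dimension exceeds two. The threshold one has been reached for randomly perturbed systems, which have infinitely many parameters; see Dekking, Simon, Sz\'ekely, and Szekeres \cite{DSSS} and B\'ar\'any and Rams \cite{BR}.

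The same gap between one and two appears in two classical problems. The first concerns the Bernoulli convolution $\nu_\lambda$, the distribution of $\sum_{m\ge0}\pm\lambda^m$ with independent fair signs. Solomyak \cite{Sol95} showed that $\nu_\lambda$ has an $L^2$ density for almost every $\lambda>\frac12$ and a continuous one for almost every $\lambda>2^{-1/2}$. Shmerkin \cite{Shmerkin} proved that the density is in $L^q$ for all finite $q$ outside a zero-dimensional set of parameters. We know of no earlier proof that the density is typically bounded when $\lambda<2^{-1/2}$.

The second is the conjecture of Palis \cite{Palis,PT} that the arithmetic sum of two typical dynamically defined Cantor sets either has measure zero or contains an interval. Moreira and Yoccoz \cite{MY} proved this for generic nonlinear Cantor sets, but their perturbations leave the class of affine ones. In that class, Solomyak \cite{Sol97} obtained positive measure for almost every parameter, and Takahashi \cite{Takahashi} obtained intervals after perturbations that increase the number of maps.

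In this paper we reach the threshold one in all three problems. The results are stated in Section~\ref{sec:main}. They follow from one theorem on sums of independent digits, formulated in Section~\ref{sec:models}. Its proof rests on showing that the sum of the first $n$ digits is well spread at scales exponentially smaller than the size of the $n$th digit. This is done in Sections~\ref{sec:aligned} and \ref{sec:conc}. We deduce the regularity of densities in Section~\ref{sec:dens}, treat attractors and level sets in Section~\ref{sec:birkhoff}, and finish with sums and projections in Section~\ref{sec:sums}.

\section{Main results}\label{sec:main}

\subsection{Notation}

We write $B(x,r)=[x-r,x+r]$, and $|A|$ for the Lebesgue measure of a set $A$. The words of length $n$ form the set $\Sigma_n$, the first $n$ letters of $\iii$ form the word $\iii|_n$, and $[u]$ is the cylinder determined by a finite word $u$.

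Given $r_1,\ldots,r_N\in(-1,1)\setminus\{0\}$ and $a\in\R^N$, let $f_i(x)=r_ix+a_i$. For a finite word $\iii=i_1\cdots i_n$, put $f_\iii=f_{i_1}\circ\cdots\circ f_{i_n}$ and $r_\iii=r_{i_1}\cdots r_{i_n}$. The coding map is $\pi_a(\iii)=\lim_nf_{\iii|_n}(0)$ and the attractor is $X_a=\pi_a(\Sigma)$. Let $\MM_\sigma(\Sigma)$ be the set of invariant probability measures. For $\mu\in\MM_\sigma(\Sigma)$, let $h(\mu)$ be its entropy, let $\chi(\mu)=-\int\log|r_{i_1}|\dd\mu(\iii)$, and let $\diml(\mu)=h(\mu)/\chi(\mu)$. The set of generic points of $\mu$ is
$$
G_\mu=\Bigl\{\iii\in\Sigma:\tfrac1n\sum_{k=0}^{n-1}\delta_{\sigma^k\iii}\to\mu\text{ weakly}\Bigr\}.
$$

A self-similar system on $\R$ or $\R^2$ is \emph{homogeneous} if its maps have the same orientation preserving linear part, and \emph{strongly separated} if the images of the attractor under its maps are disjoint. Its \emph{natural measure} is the self-similar measure with equal weights. For $0<\lambda<\frac12$, we denote by $K_\lambda$ the Cantor set generated by $\lambda x$ and $\lambda x+1-\lambda$.

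Let $U\subset\R^d$ be open, and let $\lambda\colon U\to(0,1)$ and $a_1,\ldots,a_N\colon U\to\R$ be $C^2$ functions. The systems $f_i(x)=\lambda(t)x+a_i(t)$ have the coding maps
$$
\pi_t(\iii)=\sum_{m\ge0}\lambda(t)^ma_{i_{m+1}}(t).
$$
They form a \emph{transversal family} if, whenever $\iii,\jjj\in\Sigma$ have different first letters, the function $t\mapsto\pi_t(\iii)-\pi_t(\jjj)$ and its gradient have no common zero in $U$. For a positive probability vector $(p_1,\ldots,p_N)$, we let $\nu_t$ be the image of the corresponding Bernoulli measure under $\pi_t$.

\subsection{Main theorems}

\begin{theorem}[Interior points]\label{thm:interior}
If $\sum_{i=1}^N|r_i|>1$, then $X_a$ contains an interval for Lebesgue almost every $a\in\R^N$.
\end{theorem}

\begin{theorem}[Birkhoff level sets]\label{thm:birkhoff}
Suppose that $|r_i|+|r_j|<1$ whenever $i\ne j$. For Lebesgue almost every $a\in\R^N$, the set $\pi_aG_\mu$ contains an interval for every $\mu\in\MM_\sigma(\Sigma)$ with $\diml(\mu)>1$. In particular, $\pi_aE_\Phi(\alpha)$ contains an interval for every continuous $\Phi$ and every $\alpha$ such that
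\begin{equation}\label{eq:super}
\sup\Bigl\{\diml(\mu):\mu\in\MM_\sigma(\Sigma)\text{ and }\int_\Sigma\Phi\dd\mu=\alpha\Bigr\}>1.
\end{equation}
\end{theorem}

\begin{theorem}[Densities]\label{thm:density}
\leavevmode
\begin{enumerate}
\item In a transversal family, $\nu_t$ has a H\"older continuous density for almost every $t$ such that $\max_ip_i<\lambda(t)$.
\item The Bernoulli convolution $\nu_\lambda$ has a H\"older continuous density for almost every $\lambda\in(\frac12,1)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Sums and projections]\label{thm:sums}
\leavevmode
\begin{enumerate}
\item If $X_1,X_2\subset\R$ are self-similar sets with $\dimh(X_1)+\dimh(X_2)>1$, then $X_1+tX_2$ contains an interval for almost every $t\in\R$.
\item For every $\gamma\in(0,\frac12)$, the set $K_\lambda+K_\gamma$ contains an interval for almost every $\lambda\in(0,\frac12)$ such that $\dimh(K_\lambda)+\dimh(K_\gamma)>1$.
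\item If $X\subset\R^2$ is a self-similar set with $\dimh(X)>1$, then the orthogonal projection of $X$ in almost every direction contains an interval.
\end{enumerate}
\end{theorem}

\subsection{Further discussion}

The thresholds cannot be lowered. If the strict inequality in Theorem~\ref{thm:interior}, in \eqref{eq:super}, or in Theorem~\ref{thm:sums} is reversed, then the usual covering argument shows that the set in question has dimension less than one. If $p_i>\lambda(t)$, then $\nu_t$ has no bounded density near the fixed point of $f_i$. The exceptional set in Theorem~\ref{thm:density}(2) contains the reciprocals of the Pisot numbers in $(1,2)$.

Rescaling a self-similar Cantor set does not change its contraction ratios. By Fubini's theorem, Theorem~\ref{thm:sums}(1) therefore gives the dichotomy of Palis for almost every pair in the finite-dimensional space of strongly separated self-similar Cantor sets with given numbers of maps.

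Theorem~\ref{thm:density} also has a consequence for reducible planar self-affine sets, which are excluded from \eqref{eq:spectrum}. Let $\gamma<\frac12<\lambda$ and consider the attractor of the two maps $(x,y)\mapsto(\lambda x,\gamma y)\pm(1,1)$, with its equally weighted measure. If $\nu_\lambda$ has a bounded density, then discs of radius $\gamma^n$ have measure $O(2^{-n}\gamma^n\lambda^{-n})$, while $O(2^n\lambda^n\gamma^{-n})$ such discs cover the attractor. Thus, for almost every $\lambda$, the attractor has positive and finite Hausdorff measure in dimension $1+\log(2\lambda)/\log(1/\gamma)$.

The proof runs as follows. Suppose that too many words of length $n$ project into a tiny interval. A Fourier coefficient of their distribution in that interval is then large, and conditioning it on more and more digits gives a bounded martingale. Hence, at most levels of the tree, neighbouring branches carry the same phase. Moving the parameter translates these branches against each other, so a given word has this property for very few parameters. This count alone falls just short of a contradiction. What decides the matter is that the property does not depend on the first digits of the word, whereas those digits are determined by the remaining ones and by the interval.

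The only deep result we use is Shmerkin's Frostman estimate, recalled in Theorem~\ref{thm:shmerkin}. Counting parameters scale by scale when there is no cancellation goes back to Erd\H{o}s \cite{Erdos} and Kahane \cite{Kahane}. Almost invariance under translations is central in Hochman's inverse theorem \cite{Hochman}, and Orponen \cite{Orponen} exploits near-maximal multiplicity at many scales to bound sets of directions. Our $L^2$ estimate is a simple case of the method of Peres and Schlag \cite{PSch}. We reach level sets through subsystems, as in \cite{BJKR}, and the homogeneous subsystems of Section~\ref{sec:sums} are those of Peres and Shmerkin \cite{PSh}.

All our conclusions concern subsets of the line. We do not prove that typical planar self-affine sets of affinity dimension greater than two have interior points: the count in Section~\ref{sec:aligned} saves one dimension, and the plane would require two. Nor do we decide any specific parameter, or show that the intervals persist under perturbation.

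\section{Sums of independent digits}\label{sec:models}

Fix $d\in\N$, $C\ge2$, $s\in(1,2)$, and $\tau\in\{0,1\}$. We write $A\lesssim B$ if $A\le cB$ for a constant $c$ depending only on these data and on fixed smooth functions, and $A\asymp B$ if $A\lesssim B\lesssim A$.

A \emph{model of depth $M$} on a closed cube $I\subset\R^d$ consists of finite probability spaces $D_1,\ldots,D_M$ and $C^2$ functions $x_k(i,\cdot)\colon I\to\R$, $i\in D_k$, satisfying (M1)--(M3) below. One-point spaces are allowed, and all points have positive probability. For $0\le k<l\le M$, we equip $\Sigma_{k,l}=D_{k+1}\times\cdots\times D_l$ with the product measure $\PP$ and put
$$
\pi_t(\iii)=\sum_{m=k+1}^lx_m(i_m,t),\qquad\iii\in\Sigma_{k,l}.
$$
The distribution of $\pi_t$ on $\Sigma_{k,l}$ is denoted by $\nu_t^{k,l}$. Here $\iii|_m$ means $i_{k+1}\cdots i_m$, and two words \emph{split at level $m$} if $m$ is the first index at which they differ.
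\begin{enumerate}
\item[(M1)] We have $\#D_k\le C$, and the partial derivatives of $x_k(i,\cdot)$ of order $q\in\{0,1,2\}$ are bounded by $CM^q2^{-k}$.
\item[(M2)] Every word in $\Sigma_{k,l}$ has probability at most $C2^{-s(l-k)}$.
\item[(M3)] If $\iii,\jjj\in\Sigma_{k,l}$ split at level $m$ and $g(t)=\pi_t(\iii)-\pi_t(\jjj)$, then
$$
|g(t)|\le M^{-2}2^{-m}\quad\Longrightarrow\quad C^{-1}m^\tau2^{-m}\le|\nabla g(t)|\le Cm^\tau2^{-m}.
$$
\end{enumerate}

Let $(\nu_t)$ be a family of probability measures on $\R$, indexed by a neighbourhood of a closed cube $W\subset\R^d$. We call it \emph{admissible} if, for every large $M$, the cube $W$ is covered by at most $CM^d$ cubes $I'$ of side $1/M$, and each concentric cube $I$ of side $2/M$ carries a model of depth $M$, in such a way that the following hold.
\begin{enumerate}
\item[(M4)] For $t\in I$, the measure $\nu_t$ is the convolution of $\nu_t^{0,M}$ with a probability measure.
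\item[(M5)] For almost every $t\in W$ and every $\eps>0$ there is $c(t,\eps)$ such that
$$
\nu_t^{k,l}(B(x,2^{-l}))\le c(t,\eps)2^{-(1-\eps)(l-k)}
$$
for all $x$, $k$, and $l$, in all the models whose cube contains $t$.
\end{enumerate}
Statements about $\nu_t^{k,l}$ for a given $t$ and $M$ will refer to any model with $t\in I'$.

Fix a smooth even probability density $\phi$ supported in $[-1,1]$. Write $\phi_r(x)=r^{-1}\phi(x/r)$, $\fii_r=\phi_r*\phi_r$, and $\psi_r=\fii_{r/2}-\fii_r$.

\begin{theorem}\label{thm:general}
For every admissible family there is $\eta\in(0,1)$ such that the following holds for almost every $t\in W$. If $l$ is large, $r=2^{-l}$, and $M=l-\lfloor\eta l\rfloor$, then
\begin{equation}\label{eq:LP}
\|\nu_t^{0,M}*\psi_r\|_\infty\le r^\eta\qquad\text{and}\qquad\|\nu_t^{0,M}*\psi_r'\|_\infty\le r^{\eta-1}.
\end{equation}
In particular, $\nu_t$ has a H\"older continuous density.
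\end{theorem}

We begin with two standard consequences of (M3). For each model, fix a smooth function $\omega\colon I\to[0,1]$ which equals one on $I'$, vanishes near the boundary of $I$, and satisfies $|\nabla\omega|\lesssim M$.

\begin{lemma}\label{lem:trans}
Let $\iii$ and $\jjj$ split at level $m$, and put $G(t)=2^m(\pi_t(\iii)-\pi_t(\jjj))$. Let $\Psi$ be a fixed smooth function supported in $[-2,2]$ with integral zero. If $M$ is large, then
\begin{align}
|\{t\in I:|G(t)|\le\delta\}|&\le M^4\delta&&\text{for all }\delta>0,\label{eq:sublevel}\\
\Bigl|\int_I\omega(t)\Psi(G(t)/\delta)\dd t\Bigr|&\le M^7\delta^2&&\text{for }0<\delta\le\tfrac12M^{-2}.\label{eq:osc}
\end{align}
\end{lemma}

\begin{proof}
In \eqref{eq:sublevel} we may assume that $\delta\le M^{-2}$. Divide $I$ into cubes of side comparable to $M^{-3}$. By (M1), $\nabla G$ varies by $O(1/M)$ on each of them. If one of them meets the sublevel set, then by (M3) some partial derivative of $G$ is $\gtrsim1$ in absolute value throughout that cube. Integrating first in this variable and summing over the cubes gives the bound $O(M^3\delta)$.

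Let $\Psi_1$ be the primitive of $\Psi$ supported in $[-2,2]$. Integration by parts shows that the integral in \eqref{eq:osc} equals
$$
-\delta\int_I\Psi_1(G/\delta)\,\dive\Bigl(\frac{\omega\nabla G}{|\nabla G|^2}\Bigr)\dd t.
$$
On the set $\{|G|\le2\delta\}$ the divergence is $O(M^2)$ by (M1) and (M3). Now apply \eqref{eq:sublevel}.
\end{proof}

\section{Aligned words}\label{sec:aligned}

We fix an admissible family and the constants
\begin{equation}\label{eq:constants}
\beta=\frac1{16\log_2C},\qquad H=\Bigl\lceil\frac8{(s-1)\beta}\Bigr\rceil,\qquad\kappa=\frac{s-1}{4H^2}.
\end{equation}
The definitions in this section involve two more parameters, a power of two $T\ge2$ and an integer $R\ge1$. We put
$$
L=HR\qquad\text{and}\qquad\theta=2^{-L}.
$$
The depth $M$ is always large in terms of $T$ and $R$. Let $M/2\le n\le M$, and let $j$ be the least integer such that $j\ge\beta n$ and $L$ divides $n-j$. Thus $\beta n\le j\le2\beta n$.

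A \emph{scale} is a power of two $\rho\in[2^{-2n},T2^{-n}]$, and a \emph{frequency} is a number $\xi\in\{1,\ldots,T\}$. Let $\zeta\colon\R\to[0,1]$ be the $2$-Lipschitz function that equals one on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$, and write $F(z)=\zeta(z)e^{\ii\xi z}$.

Fix $\rho$ and $\xi$. Given $\iii\in\Sigma_{j,n}$, $t\in I$, and $z\in[-2,2]$, define
$$
Z(\jjj)=z+\frac{\pi_t(\jjj)-\pi_t(\iii)}\rho,\qquad\jjj\in\Sigma_{j,n}.
$$
The event $\Omega=\{|Z|\le2\}$ contains $\iii$. Put $\QQ=\PP(\,\cdot\mid\Omega)$. For an initial segment $u$ of a word in $\Sigma_{j,n}$, let
$$
w(u)=\PP(\Omega\mid[u])\qquad\text{and}\qquad S(u)=\frac{\EE(F(Z)\mid[u])}{w(u)},
$$
the latter when $w(u)>0$. Since $F(Z)$ vanishes outside $\Omega$, the number $S(u)$ is the $\QQ$-expectation of $F(Z)$ given $[u]$.

Let $k\in\{j+L,j+2L,\ldots,n\}$ and $u=\iii|_k$. If $k\le n-\sqrt n$, let $V$ be the set of extensions $v\in\Sigma_{j,k+L}$ of $u$ with $w(v)>0$ and $|S(v)-S(u)|\le\theta$. We identify a set of words with the union of their cylinders. The level $k$ is \emph{good} for $(\iii,t,z,\rho,\xi)$ if $k\le n-\sqrt n$ and
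\begin{enumerate}
\item[(G1)] $|S(u)|\ge32/\xi$,
\item[(G2)] $\QQ([\iii|_{k+R}]\mid[u])\le\frac12$,
\item[(G3)] $\iii|_{k+L}\in V$ and $\QQ(V\mid[u])\ge1-\theta$.
\end{enumerate}
The word $\iii\in\Sigma_{j,n}$ is \emph{aligned at $t$} if, for some $z$, $\rho$, and $\xi$, all but at most $2n/(HL)$ of the levels $j+L,j+2L,\ldots,n$ are good.

The next lemma is the main step: one good level confines the parameter to a thin slab. Write
$$
\delta_k=2^k\rho/n^\tau\qquad\text{and}\qquad C_1=48dCT^2/\beta.
$$

\begin{lemma}\label{lem:slab}
Suppose that $(d+1)T^2\theta<\frac12$. Fix $\iii$, $\rho$, $\xi$, $k$, and an interval $\ZZ\subset[-2,2]$ of length $\theta$. Let $\TT\subset I$ have diameter at most $\delta_k/C_1$, and suppose that for each $t\in\TT$ there is $z\in\ZZ$ such that $k$ is good for $(\iii,t,z,\rho,\xi)$. Then $\TT$ lies within distance $C_12^{R-L}\delta_k$ of a hyperplane.
\end{lemma}

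\begin{proof}
Fix $t\in\TT$ and a corresponding $z$. Let $t'\in\TT$ be arbitrary, with a corresponding $z'$, and mark the objects defined by $(t',z')$ with a prime. All words considered below begin with $u=\iii|_k$.

We first compare $Z'$ with $Z$. Let $b(\jjj)$ be the gradient of $\pi_t(\jjj)-\pi_t(\iii)$ at the fixed point $t$. Since $2^{-k}\delta_k\le\rho$ and $\delta_k\le T2^{-\sqrt n}$, Taylor's formula and (M1) give
\begin{equation}\label{eq:taylor}
\bigl|Z'(\jjj)-Z(\jjj)-\rho^{-1}\langle b(\jjj),t'-t\rangle\bigr|\le|z'-z|+O(M^2\delta_k)\le2\theta.
\end{equation}
Call $\jjj$ \emph{near} if $|Z(\jjj)|\le M^2$. By (M1) and \eqref{eq:taylor}, $|Z'-Z|\lesssim M$, so every word in $\Omega\cup\Omega'$ is near. Suppose that two near words $\jjj$ and $\jjj'$ split at level $m$. If $m\le n-\sqrt n/2$, then $|\pi_t(\jjj)-\pi_t(\jjj')|\le2M^2\rho\le M^{-2}2^{-m}$, and (M3) yields
\begin{equation}\label{eq:gradient}
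C^{-1}\beta n^\tau2^{-m}\le|b(\jjj)-b(\jjj')|\le Cn^\tau2^{-m}.
\end{equation}
If $m>n-\sqrt n/2$, then (M1) gives $|b(\jjj)-b(\jjj')|\le O(M2^{-m})\le2^{-k-L}$. As $b(\iii)=0$, it follows that every near word satisfies
\begin{equation}\label{eq:smallshift}
\rho^{-1}|\langle b(\jjj),t'-t\rangle|\le C/C_1\le1/(2T)\qquad\text{and}\qquad|Z'(\jjj)-Z(\jjj)|\le1.
\end{equation}
In particular,
\begin{equation}\label{eq:supports}
|Z(\jjj)|\le1\ \text{ or }\ |Z'(\jjj)|\le1\quad\Longrightarrow\quad\jjj\in\Omega\cap\Omega'.
\end{equation}

For each $v\in V$ choose a word $\jjj_v\in\Omega\cap[v]$, taking $\jjj_{v_0}=\iii$ for $v_0=\iii|_{k+L}$. These choices do not depend on $t'$. Put
$$
\Delta_v=\rho^{-1}\langle b(\jjj_v),t'-t\rangle.
$$
Near words in $[v]$ split after level $k+L$. Hence the preceding estimates give $|Z'-Z-\Delta_v|\le3\theta$ for all of them. Together with \eqref{eq:supports}, this shows that
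$$
|F(Z')-e^{\ii\xi\Delta_v}F(Z)|\le\bigl(2(|\Delta_v|+3\theta)+3T\theta\bigr)\mathbf 1_\Omega
$$
on $[v]$, and therefore
\begin{equation}\label{eq:rotate}
\bigl|\EE(F(Z')\mid[v])-e^{\ii\xi\Delta_v}\EE(F(Z)\mid[v])\bigr|\le(2|\Delta_v|+9T\theta)\,w(v).
\end{equation}

We next compare phases. Write $e(y)=y/|y|$ for $y\in\mathbb C\setminus\{0\}$, and recall that $|e(y)-e(y')|\le2|y-y'|/|y|$. Let $v\in V\cap V'$. By (G1), both $|S(v)|$ and $|S'(v)|$ are at least $16/\xi$. Thus \eqref{eq:rotate} gives
$$
|e(S'(v))-e^{\ii\xi\Delta_v}e(S(v))|\le\tfrac14\xi|\Delta_v|+2T^2\theta.
$$
Moreover, $|e(S(v))-e(S(u))|\le T\theta/16$, and the same holds for $S'$. The number $\Theta=e(S'(u))/e(S(u))$ therefore satisfies
$$
|\Theta-e^{\ii\xi\Delta_v}|\le\tfrac14\xi|\Delta_v|+3T^2\theta.
$$
By (G3) this applies to $v_0$, for which $\Delta_{v_0}=0$. Hence $|\Theta-1|\le3T^2\theta$. Since $\xi|\Delta_v|\le1$ by \eqref{eq:smallshift}, we have $|e^{\ii\xi\Delta_v}-1|\ge\frac12\xi|\Delta_v|$. We conclude that
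\begin{equation}\label{eq:confined}
|\Delta_v|\le24T^2\theta\qquad\text{for all }v\in V\cap V'.
\end{equation}

It remains to find a suitable $v$. For $v\in V$, \eqref{eq:supports} gives
$$
w'(v)\ge|\EE(F(Z)\mid[v])|=|S(v)|w(v)\ge w(v)/T.
$$
In the same way, $w(u)\ge|S'(u)|w'(u)\ge w'(u)/T$. As $\QQ([v]\mid[u])=\PP([v]\mid[u])w(v)/w(u)$, we obtain $\QQ([v]\mid[u])\le T^2\QQ'([v]\mid[u])$ for all $v\in V$. By (G3) for $t'$,
\begin{equation}\label{eq:common}
\QQ(V\setminus V'\mid[u])\le T^2\theta.
\end{equation}
Let $V_*$ consist of those $v\in V$ that do not begin with $\iii|_{k+R}$. By (G2) and (G3), $\QQ(V_*\mid[u])\ge\frac12-\theta>dT^2\theta$.

Choose $t_1,\ldots,t_q\in\TT$, $q\le d$, so that the vectors $t_i-t$ form a basis of the span of $\TT-t$ and their parallelepiped has at least half of the largest possible volume. By Cramer's rule, every vector in $\TT-t$ is a combination of them with coefficients in $[-2,2]$. By \eqref{eq:common}, some $v\in V_*$ belongs to $V'$ for each of the choices $t'=t_1,\ldots,t_q$. Then \eqref{eq:confined} gives
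$$
|\langle b(\jjj_v),t'-t\rangle|\le48dT^2\theta\rho\qquad\text{for all }t'\in\TT.
$$
The words $\jjj_v$ and $\iii$ split at a level $m\le k+R$, so $|b(\jjj_v)|\ge C^{-1}\beta n^\tau2^{-k-R}$ by \eqref{eq:gradient}. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:aligned}
For every $T$ there is $R_0(T)$ such that the following holds for all $R\ge R_0(T)$ and almost every $t\in W$. If $M$ is large and $M/2\le n\le M$, then
$$
\PP(\{\iii\in\Sigma_{j,n}:\iii\text{ is aligned at }t\})\le2^{j-n+6n/H}.
$$
\end{proposition}

\begin{proof}
Fix a model and a word $\iii$. Fix also $\rho$, $\xi$, one of the $4/\theta$ intervals $\ZZ$ of length $\theta$ that tile $[-2,2]$, and a set $\Lambda\subset\{j+L,\ldots,n\}$ of levels with
$$
(n-j)/L-2n/(HL)\le\#\Lambda\le n/L.
$$
Let $\TT$ be the set of $t\in I$ for which all levels in $\Lambda$ are good for some $z\in\ZZ$. For $k\in\{j,j+L,\ldots,n\}$, let $\TT_k$ be the union of the cubes in the standard grid of side $\delta_k$ that meet $\TT$. The grids are nested, so $\TT_{k-L}\subset\TT_k$. Since $\delta_n\le T$, we have $|\TT_n|\le(3T)^d$.

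If $k\in\Lambda$, divide each cube of $\TT_k$ into $O(C_1^d)$ cubes of diameter at most $\delta_k/C_1$, and apply Lemma~\ref{lem:slab} in each of them. As $\delta_{k-L}=2^{-L}\delta_k$, we get
$$
|\TT_{k-L}|\le C_22^{R-L}|\TT_k|,
$$
where $C_2\ge1$ depends on $T$ but not on $R$. Consequently,
$$
|\TT_j|\le(3T)^d(C_22^{R-L})^{\#\Lambda}\le(3T)^dC_2^{n/L}2^{j-n+3n/H}.
$$
Choose $R_0(T)$ so that Lemma~\ref{lem:slab} applies and $2C_2\le2^R$ whenever $R\ge R_0(T)$. There are at most $2^{n/L}$ choices of $\Lambda$, and $(2C_2)^{n/L}\le2^{n/H}$. The number of choices of $\rho$, $\xi$, and $\ZZ$ grows linearly in $n$. Thus, for large $M$, the parameters at which $\iii$ is aligned lie in a Borel set of measure at most $2^{j-n+5n/H}$.

Averaging over $\iii$ and using Markov's inequality, we see that the asserted bound fails only on a set of measure at most $2^{-n/H}$. For each $M$ there are polynomially many models and values of $n$, so the Borel--Cantelli lemma finishes the proof.
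\end{proof}

\section{Concentration below the natural scale}\label{sec:conc}

Condition (M5) controls $\nu_t^{0,n}$ down to the scale $2^{-n}$. We now go below that scale. It is essential that the constant $\kappa$ from \eqref{eq:constants} does not depend on $\eps$.

\begin{proposition}\label{prop:conc}
For almost every $t\in W$ and every $\eps\in(0,1)$, the following holds for all large $M$. If $M/2\le n\le M$, then
$$
\nu_t^{0,n}(B(x,r))\le2^{\eps n+1}r\qquad\text{for all }x\in\R\text{ and }r\ge2^{-(1+\kappa)n}.
$$
\end{proposition}

\begin{proof}
There are at most $C^{4\beta n}=2^{n/4}$ pairs of words in $\Sigma_{0,\lfloor2\beta n\rfloor}$, and distinct ones split at a level at most $n/8$. By \eqref{eq:sublevel} and the Borel--Cantelli lemma, for almost every $t$ and all large $M$,
\begin{equation}\label{eq:separation}
|\pi_t(u)-\pi_t(u')|>2^{-3n/4}\qquad\text{for distinct }u,u'\in\Sigma_{0,m},\ m\le2\beta n.
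\end{equation}
Fix a parameter $t$ that satisfies \eqref{eq:separation}, (M5), and Proposition~\ref{prop:aligned} for all $T$ and all $R\ge R_0(T)$. Put $\gamma=\eps/4$. Choose first $T$ and then $R\ge R_0(T)$ so that
\begin{equation}\label{eq:TR}
T^\gamma/4>1+128(1+\log T)\qquad\text{and}\qquad2c_1^2\le2^{\kappa L},
\end{equation}
where $c_1=\max\{C,(2T+C+1)c(t,\kappa)\}$.

Write $\nu=\nu_t^{0,n}$ and $r_0=2^{-\lceil(1+\kappa)n\rceil}$. It suffices to show that $\nu(B(x,r_0))\le2^{\eps n}r_0$ for all $x$, since a larger interval can be covered by intervals of this size. Suppose that this fails and that $M$ is large.

\smallskip
\emph{Step 1: a large Fourier coefficient.}
Let $(x,\rho_0)$ maximize $\nu(B(x,\rho_0))/\rho_0^{1-\gamma}$ over $x\in\R$ and powers of two $\rho_0\ge r_0$. The maximum exceeds $2^{\eps n}r_0^\gamma\ge2^{2\gamma n}$. By (M5), the quotient is at most $\max\{1,c(t,\gamma)2^{\gamma n}\}$ when $\rho_0\ge2^{-n}$. Hence $\rho_0<2^{-n}$, and $\rho=T\rho_0$ is a scale. On $\Sigma_{0,n}$ define
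$$
Z(\iii)=\frac{\pi_t(\iii)-x}\rho,\qquad\Omega=\{|Z|\le2\},\qquad\QQ=\PP(\,\cdot\mid\Omega).
$$
The choice of $(x,\rho_0)$ gives
\begin{equation}\label{eq:peak}
\PP(\Omega)\ge r_0\qquad\text{and}\qquad\QQ(|Z|\le1/T)\ge(2T)^{\gamma-1}.
\end{equation}
The Fej\'er kernel $\sum_{|\xi|<T}(1-|\xi|/T)e^{\ii\xi z}$ is non-negative, and it is at least $T/2$ for $|z|\le1/T$. Therefore
$$
T^\gamma/4\le1+2\sum_{\xi=1}^{T-1}\Bigl|\int\zeta(Z)e^{\ii\xi Z}\dd\QQ\Bigr|.
$$
By \eqref{eq:TR}, there is a frequency $\xi$ such that $|\int F(Z)\dd\QQ|>64/\xi$.

Let $S_k(\iii)$ be the $\QQ$-expectation of $F(Z)$ given $[\iii|_k]$. This is a martingale bounded by one. Write $\iii\in\Omega$ as $\iii=\iii'\iii''$, where $\iii'\in\Sigma_{0,j}$ and $\iii''\in\Sigma_{j,n}$. For $\jjj\in\Sigma_{j,n}$ we have
$$
Z(\iii'\jjj)=Z(\iii)+\frac{\pi_t(\jjj)-\pi_t(\iii'')}\rho.
$$
Thus, conditionally on $[\iii']$, the present $Z$, $\QQ$, and $S_k$ are the objects that Section~\ref{sec:aligned} attaches to $(\iii'',t,Z(\iii),\rho,\xi)$. In the next two steps, conditions (G1)--(G3) refer to these data.

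\smallskip
\emph{Step 2: conditions \textup{(G1)} and \textup{(G3)}.}
Stop the martingale when its modulus first drops below $32/\xi$. Optional stopping gives
$$
64/\xi<|S_0|\le32/\xi+\QQ(|S_k|\ge32/\xi\text{ for all }k\le n).
$$
Hence (G1) holds at all levels with $\QQ$-probability at least $32/T$.

The increments $S_{k+L}-S_k$, $k\in\{j+L,\ldots,n-L\}$, are orthogonal, so their second moments sum to at most one. By Markov's inequality, the expected number of levels at which (G3) fails is at most $\theta^{-2}+\theta^{-3}$. Thus (G3) fails at no more than $\sqrt n$ levels, outside an event whose $\QQ$-probability tends to zero as $M\to\infty$.

\smallskip
\emph{Step 3: condition \textup{(G2)}.}
Cut $\{1,\ldots,n\}$ into at most $2n/L+1$ blocks at the points $k$ and $k+R$, where $k\in\{j,j+L,\ldots,n-L\}$. Consider one block $(k,l]$. A word $\iii\in\Omega$ satisfies $|\pi_t(\iii|_l)-x|\le(2T+C)2^{-l}$. By (M5), the $\PP$-probability of this inequality given $\iii|_k$ is at most
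$$
c_12^{-(1-\kappa)(l-k)}.
$$
If (G2) fails at level $k$, then $\iii|_{k+R}$ is the unique extension of $\iii|_k$ with conditional $\QQ$-probability greater than $\frac12$. By (M2), the $\PP$-probability of this given $\iii|_k$ is at most
$$
C2^{-sR}\le c_12^{-(1-\kappa)R}2^{-(s-1)R}.
$$
Multiply these bounds over the blocks, and sum over the possible sets of levels at which (G2) fails. The set of $\iii\in\Omega$ for which (G2) fails at more than $n/(HL)$ levels then has $\PP$-measure at most
$$
2^{n/L}c_1^{2n/L+1}2^{-(1-\kappa)n}2^{-(s-1)n/H^2}\le c_12^{-n-2\kappa n},
$$
by \eqref{eq:constants} and \eqref{eq:TR}. By \eqref{eq:peak}, its $\QQ$-measure is at most $2c_12^{-\kappa n}$.

\smallskip
\emph{Step 4: the contradiction.}
At most $\sqrt n+1$ levels exceed $n-\sqrt n$, and $n/(HL)+2\sqrt n+1\le2n/(HL)$ for large $M$. By Steps 2 and 3, the word $\iii''$ is therefore aligned at $t$ with $\QQ$-probability at least $1/T$. So, by \eqref{eq:peak},
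$$
\PP(\{\iii\in\Omega:\iii''\text{ is aligned at }t\})\ge r_0/T\ge2^{-n-\kappa n}/(2T).
$$
On the other hand, $4\rho<2^{-3n/4}$. By \eqref{eq:separation}, for each $\iii''$ there is at most one $\iii'$ with $\iii'\iii''\in\Omega$. Hence (M2), Proposition~\ref{prop:aligned}, and $(s-1)j\ge8n/H$ bound the same probability from above by
$$
C2^{-sj}\,2^{j-n+6n/H}\le C2^{-n-2n/H}.
$$
Since $\kappa<1/H$, the two bounds are incompatible for large $M$.
\end{proof}

\section{Densities}\label{sec:dens}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put $\eta=(s-1)\kappa/20$. For large $l$, let
$$
r=2^{-l},\qquad M=l-\lfloor\eta l\rfloor,\qquad n=\lceil l/(1+\kappa)\rceil.
$$
Then $M/2\le n<M$, $r\ge2^{-(1+\kappa)n}$, and $l-n\ge\kappa l/2$. We factor
\begin{equation}\label{eq:factor}
\nu_t^{0,M}*\psi_r=\bigl(\nu_t^{0,n}*(\phi_{r/2}+\phi_r)\bigr)*Y_t,\qquad Y_t=\nu_t^{n,M}*(\phi_{r/2}-\phi_r).
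\end{equation}
By Proposition~\ref{prop:conc} with $\eps=\eta$, for almost every $t$ and all large $l$ the first factor is $O(2^{\eta l})$ and its derivative is $O(2^{\eta l}/r)$.

To estimate $Y_t$, let $\Psi=(\phi_{1/2}-\phi)*(\phi_{1/2}-\phi)$. This function has integral zero, and
$$
\|Y_t\|_2^2=\frac1r\sum_{\iii,\jjj\in\Sigma_{n,M}}\PP(\iii)\PP(\jjj)\Psi\Bigl(\frac{\pi_t(\iii)-\pi_t(\jjj)}r\Bigr).
$$
By (M2), the pairs that split at level $m$ have total mass $O(2^{-s(m-n)})$, and the diagonal has mass $O(2^{-s(M-n)})$. To the former we apply \eqref{eq:osc} with $\delta=2^{m-l}$. Since $2(l-m)\ge s(M-m)$, this gives
$$
2^{-n}\int_I\omega(t)\|Y_t\|_2^2\dd t\lesssim M^82^{l-n}2^{-s(M-n)}\le M^82^{-(s-1)(l-n)+s\eta l}\le M^82^{-8\eta l}.
$$
The function $Y_t$ is supported in an interval of length $O(2^{-n})$, so $\|Y_t\|_1^2\lesssim2^{-n}\|Y_t\|_2^2$. By Markov's inequality and the Borel--Cantelli lemma, $\|Y_t\|_1\le2^{-3\eta l}$ for almost every $t$ and all large $l$. Now \eqref{eq:LP} follows from \eqref{eq:factor}.

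By (M4), the bounds \eqref{eq:LP} also hold with $\nu_t$ in place of $\nu_t^{0,M}$. Hence the series in
\begin{equation}\label{eq:series}
\nu_t=\nu_t*\fii_{2^{-l_0}}+\sum_{l\ge l_0}\nu_t*\psi_{2^{-l}}
\end{equation}
converges uniformly when $l_0$ is large. The increment of its $l$th term over a distance $\delta$ is at most $2^{-\eta l}\min\{2,2^l\delta\}$. Summing over $l$ gives $O(\delta^\eta)$.
\end{proof}

Condition (M5) will always come from the following theorem. A system on the line is \emph{exponentially separated} if there is $c>0$ such that, for infinitely many $m$, the points $f_\iii(0)$, $\iii\in\Sigma_m$, are distinct and $c^m$-separated.

\begin{theorem}[Shmerkin]\label{thm:shmerkin}
For each of the following collections of measures and each $\eps>0$, there is $c$ such that $\nu(B(x,r))\le cr^{1-\eps}$ for all $x$, all $r\in(0,1)$, and all $\nu$ in the collection.
\begin{enumerate}
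\item A single self-similar measure of an exponentially separated homogeneous system on $\R$ with ratio $\lambda$ and weights $p_i<\lambda$.
\item The distributions of $Y_1+uY_2$, where $u$ ranges over a compact subset of $(0,\infty)$. Here $Y_1$ and $Y_2$ are independent and distributed by the natural measures of two strongly separated homogeneous systems on $\R$, whose dimensions have sum greater than one and whose ratios satisfy $\log\lambda_1/\log\lambda_2\notin\mathbb Q$.
\item All orthogonal projections of the natural measure of a strongly separated homogeneous system on $\R^2$ which has dimension greater than one and whose rotation has infinite order.
\end{enumerate}
\end{theorem}

\begin{proof}
These measures have $L^q$ dimension one for all $q>1$ by \cite[Theorems 6.2, 7.2, and 8.2]{Shmerkin}, and the convergence is uniform over each collection by \cite[Theorem 1.11]{Shmerkin}. Taking $q$ large gives the claim; see \cite[Lemma 1.7]{Shmerkin}.
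\end{proof}

All our models are obtained by \emph{grouping}. The measure $\nu_t$ will be the distribution of a sum of independent terms, each with a nominal size of the form $\lambda(t)^m$. Given a cube $I$ of side $2/M$ with centre $t_0$, we assign a term to level $k$ if $2^{-k}<\lambda(t_0)^m\le2^{1-k}$. For $k\le M$, we let $x_k$ be the sum of the boundedly many terms of level $k$, and $D_k$ the product of their probability spaces. These terms have $m\lesssim M$, and so
\begin{equation}\label{eq:grouping}
\lambda(t)^m\asymp2^{-k}\qquad\text{for all }t\in I.
\end{equation}
Conditions (M1) and (M4) follow at once. The terms of level greater than $l$ have sum $O(2^{-l})$. Hence (M5) holds if the distributions of the sums of all terms of level greater than $k$, dilated by $2^k$, satisfy the conclusion of Theorem~\ref{thm:shmerkin} uniformly.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
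(1) It suffices to work on a closed cube $W\subset U$, in a neighbourhood of which $\max_ip_i\le\lambda(t)^s$ for some $s\in(1,2)$. Group the terms $\lambda(t)^ma_{i_{m+1}}(t)$. The choice of $s$ gives (M2).

By transversality and compactness, the functions $G(t)=\pi_t(\iii)-\pi_t(\jjj)$, where $\iii,\jjj\in\Sigma$ have different first letters, satisfy $|G|+|\nabla G|\asymp1$ near $W$. If two words of the model split at level $k$, then the difference of their sums is $g=\lambda^mG$, with such a function $G$ and with $\lambda^m$ as in \eqref{eq:grouping}. If $|g(t)|\le M^{-2}2^{-k}$, then $|G(t)|\lesssim M^{-2}$, and
$$
|\nabla g(t)|=\lambda(t)^m\bigl(|\nabla G(t)|+O(1/M)\bigr)\asymp2^{-k}.
$$
This is (M3) with $\tau=0$.

The argument for \eqref{eq:sublevel}, now with cubes of a fixed size, gives $|\{t\in W:|G(t)|\le\delta\}|\lesssim\delta$. Taking $\delta=N^{-3m}$ and summing over the pairs in $\Sigma_m$, we see that almost every system in the family is exponentially separated. The sum of the terms of level greater than $k$ is distributed as a dilate of $\nu_t$ by a factor comparable to $2^{-k}$. Thus Theorem~\ref{thm:shmerkin}(1) gives (M5), and Theorem~\ref{thm:general} applies.

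(2) We use the transversality estimates of Peres and Solomyak \cite{PS96}. A power series $1+\sum_{m\ge1}b_m\lambda^m$ with $b_m\in\{-1,0,1\}$ has no double zero in $(0,2^{-2/3}]$. It has none in $(0,2^{-1/2}]$ if $b_m=0$ for all $m\equiv1\pmod3$, or if $b_m=0$ for all $m\equiv2\pmod3$.

The first fact and part (1) settle the interval $(\frac12,2^{-2/3})$. For $\lambda\in(2^{-2/3},2^{-1/2})$, consider, as in \cite{PS96}, the distribution of $\sum_{m\ge0}\lambda^{3m}(\pm1\pm\lambda)$. It is self-similar with ratio $\lambda^3$ and weights $\frac14<\lambda^3$, and the family is transversal by the second fact. So it has a H\"older continuous density for almost every such $\lambda$. It is a convolution factor of $\nu_\lambda$, and convolution with a probability measure preserves H\"older continuity. Finally, $\nu_{\lambda^2}$ is a convolution factor of $\nu_\lambda$, and repeated squaring takes every $\lambda\in(2^{-1/2},1)$ into $(\frac12,2^{-1/2}]$.
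\end{proof}

\section{Birkhoff averages}\label{sec:birkhoff}

To pass from one subsystem to another, we need more than a density. The extra information comes from the fact that \eqref{eq:LP} concerns a scale much smaller than $2^{-M}$.

\begin{proposition}\label{prop:cover}
Consider a transversal family of $N$ maps with a constant ratio $\lambda>1/N$. For almost every $t$, the attractor contains a compact non-degenerate interval $J$ with the following property. For every non-degenerate interval $J'$ and all sufficiently large $m$,
$$
J\subset\bigcup_{\iii\in\Sigma_m}f_\iii(J').
$$
\end{proposition}

\begin{proof}
Take equal weights, and let $t$ satisfy Theorem~\ref{thm:general}. As $\lambda$ is constant, the grouping does not depend on the cube. Let $\nu^{(m)}$ be the distribution of $f_\iii(0)$, $\iii\in\Sigma_m$. It has $\nu_t^{0,M}$ as a convolution factor whenever $2^{-M}\ge\lambda^m$. Let $l_m$ be the largest $l$ for which this inequality holds with $M=l-\lfloor\eta l\rfloor$, and put $\rho_m=2^{-l_m}$. Then $\rho_m/\lambda^m\to0$, and
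$$
\nu^{(m)}*\fii_{\rho_m}=\nu^{(m)}*\fii_{2^{-l_0}}+\sum_{l_0\le l<l_m}\nu^{(m)}*\psi_{2^{-l}}.
$$
By \eqref{eq:LP}, the $l$th term is bounded by $2^{-\eta l}$. As $m\to\infty$, each term converges uniformly to the corresponding term of \eqref{eq:series}. Hence $\nu^{(m)}*\fii_{\rho_m}$ converges uniformly to the density of $\nu_t$.

Choose $J$ so that this density is positive on a neighbourhood of $J$, and let $y$ be an interior point of $J'$. For all large $m$ and all $x\in J$, the function $\nu^{(m)}*\fii_{\rho_m}$ is positive at $x-\lambda^my$. So there is $\iii\in\Sigma_m$ with $|f_\iii(0)-x+\lambda^my|\le2\rho_m$. This means that $|f_\iii^{-1}(x)-y|\le2\rho_m/\lambda^m$, and hence $f_\iii^{-1}(x)\in J'$ for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:birkhoff}]
If $\iii,\jjj\in\Sigma$ are distinct, then $a\mapsto\pi_a(\iii)-\pi_a(\jjj)$ is a non-zero linear form. Indeed, after removing the common prefix, we may assume that $\iii$ and $\jjj$ begin with different letters $i$ and $j$. Take $a_i=1-|r_i|$, $a_j=|r_j|-1$, and all other translations zero. Then all the maps send $[-1,1]$ into itself, and $f_i([-1,1])$ and $f_j([-1,1])$ are disjoint.

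Call $\WW\subset\Sigma_n$ a \emph{rich subsystem} if all $\iii\in\WW$ have the same ratio $r_\iii=\lambda>0$ and $\lambda\,\#\WW>1$. By the above, the maps $f_\iii$, $\iii\in\WW$, form a transversal family with parameter $a\in\R^N$. There are countably many rich subsystems, so almost every $a$ satisfies Proposition~\ref{prop:cover} for all of them. Fix such an $a$, and let $h(\mu)>\chi(\mu)$.

There are rich subsystems $\WW_k\subset\Sigma_{n_k}$, $n_k\to\infty$, such that the frequency of each finite word $u$ in the words of $\WW_k$ tends uniformly to $\mu([u])$. To see this, fix $\eps<(h(\mu)-\chi(\mu))/2$ and a large $m$. Concatenate independent words of length $m$ chosen according to $\mu$. This process has entropy at least $h(\mu)$ per letter. By the law of large numbers, for large multiples $n$ of $m$ there are at least $e^{n(h(\mu)-\eps)}$ words $\iii\in\Sigma_n$ with $|r_\iii|\ge e^{-n(\chi(\mu)+\eps)}$ in which the frequency of each $u$ with at most $k$ letters is within $1/k$ of $\mu([u])$. Here $m$ is taken large in terms of $k$. The ratio $r_\iii$ takes only polynomially many values on $\Sigma_n$. Keep the words with the most common value, and concatenate them in pairs to make the ratio positive.

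Let $J_k\subset X_a$ be the interval given by Proposition~\ref{prop:cover} for $\WW_k$. Choose $m_k\ge kn_{k+1}$ so large that $J_k$ is covered by the intervals $f_\iii(J_{k+1})$, $\iii\in\WW_k^{m_k}$. Given $x\in J_1$, we can then choose $\iii_k\in\WW_k^{m_k}$ successively so that
$$
x\in f_{\iii_1\cdots\iii_k}(J_{k+1})\subset f_{\iii_1\cdots\iii_k}(X_a)\qquad\text{for all }k.
$$
The sequence $\iii=\iii_1\iii_2\cdots$ satisfies $\pi_a(\iii)=x$. It is a concatenation of blocks whose lengths tend to infinity, whose frequencies tend to those of $\mu$, and whose lengths are negligible compared with their positions. Hence $\iii\in G_\mu$, and $J_1\subset\pi_aG_\mu$. The last assertion follows because $G_\mu\subset E_\Phi(\int\Phi\dd\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interior}]
Suppose first that $|r_i|+|r_j|<1$ for all $i\ne j$. Let $s>1$ satisfy $\sum_i|r_i|^s=1$. The Bernoulli measure with weights $|r_i|^s$ has Lyapunov dimension $s$, so Theorem~\ref{thm:birkhoff} applies.

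Suppose next that $|r_i|+|r_j|\ge1$ for some $i\ne j$. For almost every $a$, the maps $f_i$ and $f_j$ have different fixed points. Let $J$ be the convex hull of the attractor of these two maps. The intervals $f_i(J),f_j(J)\subset J$ contain opposite endpoints of $J$, and their total length is at least $|J|$. So they cover $J$, and $J\subset X_a$.
\end{proof}

\section{Sums and projections}\label{sec:sums}

We first recall the subsystems of Peres and Shmerkin \cite{PSh}.

\begin{lemma}\label{lem:subsystem}
Let $X$ be a self-similar set of positive dimension in $\R$ or $\R^2$, and let $\eps>0$. Then $X$ contains the attractor of a strongly separated homogeneous system with dimension greater than $\dimh(X)-\eps$.
\end{lemma}

\begin{proof}
For small $\delta$, the set $X$ has a $3\delta$-separated subset with at least $\delta^{\eps/2-\dimh(X)}$ points. Each of these points lies in a set $f_\iii(X)$ whose diameter is at most $\delta$ and comparable to $\delta$, and these sets are disjoint. The words $\iii$ have length $O(\log(1/\delta))$. The linear parts of the maps generate a virtually abelian group, so those of the $f_\iii$ take at most $(\log(1/\delta))^{O(1)}$ values. Keep the maps with the most common linear part, and compose them in pairs to preserve orientation.
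\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
In each case we find an admissible family of measures supported on translates of the sets in question. By Theorem~\ref{thm:general}, almost all of these measures have continuous densities, so their supports contain intervals. The models are obtained by grouping, and (M2) follows from the assumption on the dimensions. It remains to check (M3) and (M5).

(1) By Lemma~\ref{lem:subsystem}, we may assume that $X_1$ and $X_2$ come from strongly separated homogeneous systems with ratios $\lambda_1$ and $\lambda_2$. Replacing $X_2$ by $-X_2$ if necessary, we may restrict $t$ to a compact interval in $(0,\infty)$. Let $\nu_t$ be the distribution of $Y_1+tY_2$, where $Y_1$ and $Y_2$ are independent and distributed by the natural measures.

If $\log\lambda_1/\log\lambda_2$ is rational, we pass to iterates with a common ratio. Then $\nu_t$ is self-similar, the family is transversal by strong separation, and Theorem~\ref{thm:density}(1) applies. Otherwise, group the terms of the two series for $Y_1$ and $tY_2$, with nominal sizes $\lambda_1^m$ and $\lambda_2^m$. For two words that split at level $k$ we have $g(t)=g_1+tg_2$, where $\max\{|g_1|,|g_2|\}\asymp2^{-k}$ by strong separation. If $|g(t)|\le M^{-2}2^{-k}$, then $|g'(t)|=|g_2|\asymp2^{-k}$. This is (M3) with $\tau=0$. The terms of level greater than $k$ sum to a copy of $\lambda_1^{m_1}Y_1+t\lambda_2^{m_2}Y_2$ with $\lambda_1^{m_1}\asymp\lambda_2^{m_2}\asymp2^{-k}$. So (M5) follows from Theorem~\ref{thm:shmerkin}(2).

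(2) The parameter is now $\lambda$, restricted to a compact interval in $(0,\frac12)$ on which the sum of the dimensions exceeds one. For an integer $m_0\ge1$ to be chosen, consider the distribution of
$$
(1-\lambda)\sum_{m\ge m_0}\epsilon_m\lambda^m+(1-\gamma)\sum_{m\ge0}\epsilon'_m\gamma^m,
$$
where the $\epsilon_m$ and $\epsilon'_m$ are independent and uniform on $\{0,1\}$. It is supported on $K_\lambda+K_\gamma$. For two words that split at level $k$ we have $g(\lambda)=g_1(\lambda)+g_2$, where $\max\{|g_1|,|g_2|\}\asymp2^{-k}$. If $|g(\lambda)|\le M^{-2}2^{-k}$, then $|g_1(\lambda)|\asymp2^{-k}$. In that case $g_1=\lambda^mG$ for some $m\ge m_0$, where $1-2\lambda\le|G|\le1$ and $G'$ is bounded independently of $m_0$. It follows that $\lambda^m\asymp2^{-k}$ and $m\asymp k$. If $m_0$ is large, then
$$
|g'(\lambda)|=\lambda^{m-1}|mG(\lambda)+\lambda G'(\lambda)|\asymp k2^{-k}.
$$
This is (M3) with $\tau=1$. Theorem~\ref{thm:shmerkin}(2) gives (M5) whenever $\log\lambda/\log\gamma$ is irrational, which excludes only countably many $\lambda$.

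(3) By Lemma~\ref{lem:subsystem}, we may assume that $X$ comes from a strongly separated homogeneous system. Let $\nu_t$ be the image of its natural measure under $y\mapsto\langle y,(\cos t,\sin t)\rangle$. The difference $g$ of the projections of two points $y,y'\in X$ satisfies
\begin{equation}\label{eq:rotation}
g(t)^2+g'(t)^2=|y-y'|^2.
\end{equation}
If the rotation has finite order, we pass to an iterate without rotation. The projected systems then form a transversal family by \eqref{eq:rotation}, and Theorem~\ref{thm:density}(1) applies. Otherwise, group the projections of the terms of the coding series. Strong separation and \eqref{eq:rotation} give (M3) with $\tau=0$. The terms of level greater than $k$ sum to a projection of the natural measure in another direction, dilated by a factor comparable to $2^{-k}$. So (M5) follows from Theorem~\ref{thm:shmerkin}(3).
\end{proof}

\end{document}
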